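\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}

\title{Genus 1 Curves in Products of Severi--Brauer Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

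\begin{document}

\maketitle

\begin{abstract}
Clark and Saltman asked whether every Brauer class is split by a genus one
curve, and Ofek, Reichstein and Scavia extended the question to torsors under
connected linear groups. Antieau, Auel and Scavia gave a positive answer for
one Brauer class over a number field. We show that any ten Brauer classes over
a number field are split by a single genus one curve, and that so is any torsor
under an absolutely almost simple group. We then find an obstruction of a new
kind. There are twelve cyclic algebras over $\Q(t_1,\dots,t_{12})$ which are
split by a common genus one curve over every henselization, but not over the
field itself. With more variables, no torsor under an abelian variety of given
dimension splits them. The two results reflect the geometry of the moduli space
$M_{1,r}$, which is rational for $r\le 10$ and is not unirational for
$r\ge 11$.
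\end{abstract}

\section{Introduction}

Let $A$ be a central simple algebra over a field $F$. Unless $A$ is split, its
Severi--Brauer variety $\SB(A)$ has no rational points, so one looks for curves
instead. A smooth projective curve $C$ maps to $\SB(A)$ exactly when $F(C)$
splits $A$, and we then say that $C$ splits $A$. If $C$ has genus $g$, its
canonical divisor shows that the index of $A$ divides $2g-2$. Genus one is
therefore the only genus with a chance of working for all $A$. Clark and
Saltman asked whether it does.

In degree three the anticanonical curves do the job, and Saltman \cite{S}
determined which Jacobians they can have. De Jong and Ho \cite{dJH} treated
degrees up to five, and Antieau and Auel \cite{AA} treated several families of
cyclic algebras. Reichstein and Scavia \cite{RS} showed that the answer is
negative in general, using products of symbols over iterated Laurent series
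fields. Antieau, Auel and Scavia \cite{AAS} showed that it is positive over
number fields.

It is natural to go on to a product $\SB(A_1)\times\dots\times\SB(A_r)$, that
is, to ask for one curve which splits $r$ algebras. This is a case of the
question of Ofek, Reichstein and Scavia \cite[\S1.5]{ORS}: is a torsor under a
connected linear group split by a genus one curve, or at least by a torsor
under an abelian variety of given dimension? It is also a case one has to face
in order to treat simple groups, since these can have several Tits algebras.

Something new happens when $r>1$. Each Brauer class split by $C$ comes from a
Galois invariant divisor class on $C$. A genus one curve with $r$ such divisor
classes gives an elliptic curve with $r-1$ rational points besides the origin,
and so, in general, a point of the moduli space $M_{1,r}$. This space is
rational for $r\le10$ (Belorousski \cite{B}). On the other hand, as Deligne
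observed, the cusp form of weight $12$ gives a holomorphic $11$-form on a
compactification of $M_{1,11}$ (see \cite{BF}). We show that both facts have
consequences for the splitting problem.

Over a number field $k$ we prove that \emph{any ten Brauer classes are split by
one genus one curve} (Theorem~\ref{ten}). Eight of the ten may be replaced by a
Brauer class over an arbitrary \'etale $k$-algebra of degree eight. We deduce
that \emph{every torsor under an absolutely almost simple $k$-group is split by
a genus one curve} (Theorem~\ref{simple}). This answers the question of
\cite{ORS} for these groups over number fields. The case of the projective
linear groups is the main theorem of \cite{AAS}, whose proof uses the fibration
method and Demeio's theorem on homogeneous spaces with solvable stabilizers. We
take from \cite{AAS} the idea of letting the Jacobian vary, so as to have both
the right local behavior and a large Galois image. The rest of our construction
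uses only Poitou--Tate duality and one auxiliary prime.

In the other direction, let $k$ be any field of characteristic zero, let $\chi$
be a character of prime order $p$ of its absolute Galois group, and consider
the cyclic algebras $(\chi,t_i)$ over $k(t_1,\dots,t_r)$. They have a common
cyclic maximal subfield, and over every henselization they are split by a
common genus one curve. We prove that nevertheless \emph{no genus one curve
splits them all if $r\ge13$, or if $r\ge12$ and $k$ has no primitive $p$-th
root of one}. If $r$ is large in terms of $g$, then \emph{no torsor under an
abelian variety of dimension $g$ splits them all} (Theorem~\ref{twelve}). The
examples of \cite{RS} and \cite{ORS} are detected over a henselian field, while
these cannot be. They also show that smoothing a cycle of lines, the method
attributed to Artin and discussed in \cite{AAS}, can succeed over every large
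extension of a field and still fail over the field. The main ingredient is a
fact about abelian varieties. Over a purely transcendental field, an abelian
variety and its rational points descend to a subfield whose transcendence
degree is bounded in terms of the dimension alone (Theorem~\ref{descent}).

We should say what is not done here. We do not decide whether a single cyclic
algebra over an arbitrary field is split by a genus one curve. We also do not
decide the case of eleven classes, in either setting. Removing the bound in
Theorem~\ref{ten} altogether would prove that elliptic curves over $k$ have
unbounded rank (Proposition~\ref{rank}).

\section{Preliminaries}

All fields have characteristic zero, apart from residue fields of number
fields. We write $\bar F$ for an algebraic closure of $F$ and $G_F$ for its
Galois group. Genus one curves are smooth, projective and geometrically
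connected.

For a smooth projective geometrically integral variety $X$ over $F$ there is an
exact sequence
\[
\Pic(X_{\bar F})^{G_F}\xrightarrow{\ \partial\ }\Br(F)\longrightarrow\Br(F(X)),
\]
compatible with extension of $F$. Thus the classes split by $X$ are the values
of $\partial$.

Let $E/F$ be an elliptic curve and let $\delta:E(F)\to H^1(F,E[n])$ be the
Kummer map. The group $H^1(F,E[n])$ classifies pairs $(C,\Lambda)$, where $C$
is an $E$-torsor and $\Lambda$ is a Galois invariant divisor class of degree
$n$ on $C$ (\cite{O}, \cite[\S1]{CF}). If $\xi$ is the class of the pair, then
$C$ has a rational point if and only if $\xi\in\delta E(F)$. The linear system
$|\Lambda|$ is a Severi--Brauer variety of dimension $n-1$, so
$n\,\partial\Lambda=0$. The invariant divisor classes of degree zero form the
group $E(F)$, and by Lichtenbaum \cite{L} the map $\partial$ on them is the
Tate pairing. That is, with a suitable sign for the Weil pairing,
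\begin{equation}\label{cup}
\partial P=\delta P\cup\xi\qquad (P\in E(F)).
\end{equation}

Suppose $F$ is a completion of a number field. We use the following parts of
Tate's duality theory \cite[I.2, I.3]{Mi}. Cup product is a perfect pairing on
$H^1(F,E[n])$, and $\delta E(F)$ is its own annihilator. If $F$ is
nonarchimedean, $n$ is a unit and $E$ has good reduction, then $\delta E(F)$ is
the group of unramified classes. Finally, sending $C$ to the function
$P\mapsto\inv(\partial P)$ identifies $H^1(F,E)$ with the group of continuous
characters $\phi:E(F)\to\Q/\Z$ of finite order. If $C$ corresponds to $\phi$
and $F'/F$ is finite, then \eqref{cup} and the projection formula give
\begin{equation}\label{trace}
\inv_{F'}(\partial P)=\phi(\Tr_{F'/F}P)\qquad (P\in E(F')).
\end{equation}

Over a number field $k$ we use the following form of the Poitou--Tate theorem
\cite[I.4.10]{Mi}. Let $\mathcal L_v\subset H^1(k_v,E[n])$ be subgroups, equal
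to the unramified subgroup for almost all $v$. Let $\xi_v$ be local classes,
almost all zero. Then there is a $\xi\in H^1(k,E[n])$ congruent to $\xi_v$
modulo $\mathcal L_v$ at every place if and only if
\begin{equation}\label{PT}
\sum_v\inv_v(s\cup\xi_v)=0
\end{equation}
for all $s\in H^1(k,E[n])$ which lie in $\mathcal L_v^{\perp}$ at every place.

We will arrange \eqref{PT} by allowing ramification at a prime chosen with the
Chebotarev theorem. This is a familiar device; compare its use for genus one
curves by Clark and Sharif \cite{CS}. The next lemma supplies the prime. It
holds for all $n$, including even $n$.

\begin{lemma}\label{evaluate}
Let $E$ be an elliptic curve over a number field $K$. Set $M=E[n]$ and
$N=K(M)$, and assume that $\Gal(N/K)$ contains $\SL(M)$. Let $v_0\nmid n$ be a
finite place at which $E$ is a Tate curve whose parameter $q$ is a uniformizer.
Let $W\subset H^1(K,M)$ be a finite group of classes whose localizations at
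$v_0$ lie in $\delta E(K_{v_0})$. Then the evaluation map
\[
G_N\longrightarrow\Hom(W,M),\qquad h\longmapsto(s\mapsto s(h))
\]
is onto.
\end{lemma}

\begin{proof}
We first show that restriction to $G_N$ is injective on $W$. In the basis
$e_1=\zeta_n$, $e_2=q^{1/n}$ of $M$, the image of inertia at $v_0$ is generated
by $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Every point
of $E(K_{v_0})=K_{v_0}^*/q^{\Z}$ is represented by a unit, so the classes in
$W$ are unramified at $v_0$. Hence a class of $W$ which vanishes on $G_N$ is
represented by a cocycle $c$ on $\Gal(N/K)$ with $c(u)=0$.

Let $l$ be the transpose of $u$. The groups $\langle l\rangle$ and
$\langle u\rangle$ are conjugate, so $c(l)\in(l-1)M=(l-1)\langle e_1\rangle$.
Since $u$ fixes $e_1$, we can subtract the coboundary of a multiple of $e_1$
and obtain $c(u)=c(l)=0$. Now $c$ vanishes on $\SL(M)$. As $\SL(M)$ is normal
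and fixes no nonzero vector, $c=0$.

The image of the evaluation map is a subgroup of $\Hom(W,\Z/n)\otimes M$ stable
under $\SL(M)$. The elements $u-1$ and $l-1$ generate the ring $\End(M)$, so
this image is $W'\otimes M$ for a subgroup $W'\subset\Hom(W,\Z/n)$. If $W'$
were proper it would annihilate a nonzero element of $W$, contrary to what we
just proved.
\end{proof}

\section{Nine Points in the Plane}

We recall the classical construction behind the rationality of $M_{1,10}$,
allowing eight of the points to be permuted by the Galois group. Let $k$ be a
number field and $L$ an \'etale $k$-algebra of degree $8$. Set
$I=\Hom_k(L,\bar k)$. A geometric point of $R_{L/k}\PP^2\times\PP^2$ consists
of nine points $P_\sigma$ $(\sigma\in I)$ and $O$ of the plane. Let $U$ be the
open set where they are distinct and lie on a unique cubic, which is smooth.
Then $U$ is a smooth rational $k$-variety.

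A point $u\in U(F)$ gives an elliptic curve $E$ over $F$, namely the cubic with
origin $O$. It also gives a point $P\in E(L\otimes_kF)$ with conjugates
$P_\sigma$, and a point $R\in E(F)$ such that the divisor $2O+R$ is a line
section. Conversely, start with $(E,P,R)$ and embed $E$ by $|2O+R|$. If the
nine points are distinct, they lie on a second cubic only when
$\sum P_\sigma=3R$ in $E$. So all triples $(E,P,R)$ with $(P,R)$ outside a
proper closed subset come from $U(F)$.

We use Tate curves to prescribe the local behavior of these data. Their
relevance to splitting algebras goes back to Roquette \cite{R}. Let $F=k_v$ be
real or nonarchimedean, write $L\otimes_k F=\prod L_i$, and let $P_i\in E(L_i)$
be the components of $P$. If $F$ is nonarchimedean, let $f_i$ be the residue
degree of $L_i/F$ and let $m\ge1$ be any integer. If $F$ is real, let
$f_i=[L_i:F]$ and $m=2$.

\begin{lemma}\label{local}
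Let $a_i\in f_i\cdot(\frac1m\Z/\Z)$ and $b\in\frac1m\Z/\Z$. For all $u$ in a
nonempty open subset of $U(F)$ there is a continuous surjection
$\phi:E(F)\to\frac1m\Z/\Z$ such that
\[
\phi(\Tr_{L_i/F}P_i)=a_i,\qquad \phi(R)=b.
\]
In the nonarchimedean case we can require $E$ to be a Tate curve with
$\ord(q)=m$.
\end{lemma}

\begin{proof}
Take a Tate curve with $\ord(q)=m$, or with $0<q<1$ if $F$ is real. Define
$\phi$ on $E(F)=F^*/q^{\Z}$ by $\phi(z)=\ord(z)/m$, or by the sign of $z$. The
trace on points is induced by the norm on parameters. The values of $\phi$ on
$N_{L_i/F}(L_i^*)$ are the multiples of $f_i/m$. So the pairs $(P,R)$
satisfying the displayed conditions form a nonempty open set for the topology
of $F$. This set is Zariski dense, and one of its elements comes from a point
$u\in U(F)$.

It remains to see that the conditions persist near $u$. A Weierstrass equation
of $E$, and the coordinates of $R$ and $\Tr P_i$, vary continuously with $u$.
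If $F$ is real, $\phi$ records the connected component of $E(F)$ in which a
point lies. If $F$ is nonarchimedean, $E$ has split reduction of type $I_m$,
and $\phi$ records the component of the special fiber of the N\'eron model to
which a point reduces. These data do not change under a small perturbation of
the equation and the points.
\end{proof}

Let $\tilde L\subset\bar k$ be the compositum of the fields $\sigma(L)$.

\begin{lemma}\label{hilbert}
Given $n$, and nonempty open subsets of $U(k_v)$ for finitely many $v$, there
is a $u\in U(k)$ lying in all of them such that
$\Gal(\tilde L(E[n])/\tilde L)$ contains $\SL(E[n])$.
\end{lemma}

\begin{proof}
The geometric monodromy group of the family of all smooth plane cubics is
$\SL_2(\Z)$. The variety $U$ dominates the base of this family with
geometrically irreducible generic fiber. So the geometric monodromy group of
$E[n]$ over $U$ is $\SL_2(\Z/n)$, and the Galois condition fails only on a thin
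subset of $U(k)$. On a smooth rational variety the complement of a thin set
satisfies weak approximation, by the theorem of Ekedahl and Colliot-Th\'el\`ene
\cite[\S3.5]{Se}.
\end{proof}

\section{Number Fields}

We now have what we need for the first main result.

\begin{theorem}\label{ten}
Let $k$ be a number field and $L$ an \'etale $k$-algebra of degree at most $8$.
Let $\alpha\in\Br(L)$ and $\beta,\gamma\in\Br(k)$. There is a genus one curve
$C$ over $k$ such that $C_L$ splits $\alpha$ and $C$ splits $\beta$ and
$\gamma$. In particular, any ten classes in $\Br(k)$ are split by a single
genus one curve.

If $S$ is the set of places of $k$ above which one of $\alpha,\beta,\gamma$ has
a nonzero invariant, then $C$ can be chosen to have a $k_v$-point for all
$v\notin S$ with at most one exception.
\end{theorem}

\begin{proof}
Adding factors $k$ to $L$, we may assume it has degree $8$. Let
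$d=[\tilde L:k]$. Choose $n\ge2$ divisible by the orders of $\beta$ and
$\gamma$ and by $d$ times the order of $\alpha$. If $S$ contains a real place
then $n$ is even.

\smallskip
\emph{The Jacobian.} Choose distinct finite places $v_0$ and $v_\sigma$
$(\sigma\in I)$ outside $S$, prime to $n$ and split completely in $\tilde L$.
Fix an embedding of $\tilde L$ in each of the corresponding completions, so
that the factors of $L$ there are indexed by $I$. We apply Lemma~\ref{local} as
follows.
\begin{enumerate}[label=(\alph*)]
\item At $v\in S$ take $m=n$, or $m=2$ if $v$ is real. Let the $a_i$ be the
invariants of $\alpha$ at the places above $v$, and let $b=\inv_v\beta$. This
is allowed because $f_i$ divides $d$, and because complex places have invariant
zero.
\item At $v_\sigma$ take $m=n$, $a_\sigma=1/n$, $a_\tau=0$ for $\tau\ne\sigma$,
and $b=0$.
\item At $v_0$ take $m=1$.
\end{enumerate}
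Lemma~\ref{hilbert} gives $(E,P,R)$ over $k$ satisfying all of these
conditions. Set $M=E[n]$ and $N=\tilde L(M)$, so that $\Gal(N/\tilde L)$
contains $\SL(M)$. By (b), the points $P_\sigma$ are linearly independent over
$\Z/n$ in $E(\tilde L)/nE(\tilde L)$. Since $M(\tilde L)=0$, we may regard
$H^1(k,M)$ as a subgroup of $H^1(\tilde L,M)$.

\smallskip
\emph{The local curves.} For $v\in S$, let $C_v$ be the $E$-torsor over $k_v$
corresponding to the character $\phi_v$ of (a). By \eqref{trace}, on $C_v$ we
have $\partial P=\alpha$ in $\Br(L\otimes_k k_v)$ and $\partial R=\beta$ in
$\Br(k_v)$. The torsor $C_v$ is killed by $n$, so it has an invariant divisor
class $\Lambda_v$ of degree $n$. Since $\phi_v$ is onto,
$\partial E(k_v)=\Br(k_v)[n]$. After adding a point of $E(k_v)$ to $\Lambda_v$
we therefore have $\partial\Lambda_v=\gamma$ in $\Br(k_v)$. Let
$\xi_v\in H^1(k_v,M)$ be the class of $(C_v,\Lambda_v)$.

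\smallskip
\emph{The obstruction.} Let $\Sigma\subset H^1(k,M)$ be the finite group of
classes which lie in $\delta E(k_v)$ for all $v\notin S$. Define
\[
\lambda:\Sigma\to\tfrac1n\Z/\Z,\qquad
\lambda(s)=\sum_{v\in S}\inv_v(s\cup\xi_v).
\]
Let $W\subset H^1(\tilde L,M)$ be generated by $\Sigma$ and the classes
$\delta P_\sigma$. We claim that $\lambda$ extends to a homomorphism on $W$
with $\lambda(\delta P_\sigma)=0$ for all $\sigma$.

We must check that $\lambda(s)=0$ if $s\in\Sigma$ has the form
$\sum c_\sigma\delta P_\sigma$. By independence, the $c_\sigma\in\Z/n$ are
constant on the Galois orbits in $I$. So $s$ is a combination of the classes
$\delta(\Tr_{L'/k}P')$, where $L'$ is a field factor of $L$ and $P'$ is the
corresponding component of $P$. For such a class, \eqref{cup} and (a) give
\[
\lambda\bigl(\delta(\Tr_{L'/k}P')\bigr)=\sum_{v\in S}\phi_v(\Tr_{L'/k}P')
=\sum_{v\in S}\ \sum_{v'\mid v}\inv_{v'}(\alpha),
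\]
where $v'$ runs over places of $L'$. The sum includes all nonzero invariants of
$\alpha$ over $L'$, so it vanishes by reciprocity. This proves the claim.

\smallskip
\emph{The auxiliary prime.} Fix a surjection $\rho:M\to\frac1n\Z/\Z$, and note
that it has a section. By (c), Lemma~\ref{evaluate} applies to $W$ over
$\tilde L$. It gives an $h\in G_N$ with
\[
\rho(s(h))=-\lambda(s)\qquad\text{for all }s\in W.
\]
Let $N'\supset N$ be a finite Galois extension of $k$ such that all $s\in W$
vanish on $G_{N'}$. By the Chebotarev theorem there are a finite place
$w\notin S$ and an embedding $\bar k\subset\bar k_w$ such that $w$ is prime to
$n$, unramified in $N'$ and of good reduction for $E$, and such that Frobenius
acts on $N'$ as $h$. In particular $N\subset k_w$.

Evaluation at Frobenius identifies the unramified subgroup of $H^1(k_w,M)$ with
$M$. By local duality there is a $\xi_w\in H^1(k_w,M)$ such that pairing with
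$\xi_w$ induces $\rho$ on this subgroup. The classes in $W$ are unramified at
$w$, so
\begin{equation}\label{atw}
\inv_w(s\cup\xi_w)=-\lambda(s)\qquad\text{for all }s\in W.
\end{equation}

\smallskip
\emph{The global curve.} Set $\xi_v=0$ for $v\notin S\cup\{w\}$. Set
$\mathcal L_v=0$ for $v\in S$ and $\mathcal L_v=\delta E(k_v)$ for $v\notin S$.
The global classes lying in every $\mathcal L_v^\perp$ are those of $\Sigma$,
and for them \eqref{atw} is the condition \eqref{PT}. So there is a
$\xi\in H^1(k,M)$ congruent to $\xi_v$ modulo $\mathcal L_v$ at all places. Let
$(C,\Lambda)$ be the corresponding pair. We claim that on $C$,
\[
\partial P=\alpha,\qquad\partial R=\beta,\qquad\partial\Lambda=\gamma.
\]
It is enough to check this locally. Above $S$ it holds by the choice of
$\xi_v$. If $v\notin S\cup\{w\}$, then $C(k_v)\ne\emptyset$ and both sides of
each equation vanish above $v$. The last two equations now hold at every place
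but $w$, and so they hold at $w$ by reciprocity. Finally, the places of $L$
above $w$ are indexed by $I$. As $\mathcal L_w$ is isotropic, the invariant of
$\partial P$ at the place $\sigma$ is
\[
\inv_w(\delta P_\sigma\cup\xi)=\inv_w(\delta P_\sigma\cup\xi_w)
=-\lambda(\delta P_\sigma)=0,
\]
which is also the invariant of $\alpha$ there.
\end{proof}

If $L$ is split and $\alpha=\beta=0$, then $n\ge3$ can be any multiple of the
order of $\gamma$, and $\Lambda$ embeds $C$ as a curve of degree $n$ in a
Severi--Brauer variety of dimension $n-1$. In this way the proof also recovers
the twisted elliptic normal curves of \cite[Theorem~1.2]{AAS}.

\section{Simple Groups}

Let $G$ be an absolutely almost simple group over a number field $k$. Let
$\tilde G$ be its simply connected cover, $Z$ the center of $\tilde G$, and
$t_G\in H^2(k,Z)$ the Tits class. Our general reference is \cite[\S31]{KMRT}.
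We first convert classes such as $t_G$ into Brauer classes. This is the reason
for allowing an \'etale algebra in Theorem~\ref{ten}.

\begin{lemma}\label{center}
Let $\mu\subset Z$ be a $k$-subgroup. There are an \'etale $k$-algebra $L$ of
degree at most $3$ and a homomorphism $\mu\to R_{L/k}\Gm$ such that
$H^2(F,\mu)\to\Br(L\otimes_kF)$ is injective for every field $F\supset k$.
\end{lemma}

\begin{proof}
By the classification, $\mu$ is one of
\[
\mu_m,\qquad R_{K/k}\mu_2,\qquad\ker(R_{K'/k}\mu_2\to\mu_2),\qquad
\ker(R_{K/k}\mu_m\to\mu_m),
\]
where $K$ is quadratic \'etale, $K'$ is cubic \'etale, and the maps are norms.
The first two cases follow from Kummer theory and Shapiro's lemma. So do the
third, and the fourth for odd $m$, since the kernel is then a direct summand.
In the fourth case with $m=2l$, the group $\mu$ is the kernel of the isogeny
$(x,y)\mapsto(N_{K/k}(y),xy^{-l})$ of the torus $\Gm\times R_{K/k}\Gm$. This
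torus has trivial $H^1$ over every field, so we can take $L=k\times K$.
\end{proof}

Next we show that killing the Tits class is almost enough to make $G$
quasi-split. The argument follows a known pattern, found for example in
\cite{CPS}. It combines two published theorems. The first is Kato's theorem
\cite[Theorem~0.8]{Ka}: for a smooth projective geometrically connected curve
$C$ over $k$, the map
\[
H^3(k(C),\Q/\Z(2))\longrightarrow\prod_vH^3(k_v(C),\Q/\Z(2))
\]
is injective. The second \cite[Theorem~5.3]{CPS} collects work of Chernousov,
Garibaldi and others. Over a field of $2$-cohomological dimension at most $3$,
the Rost invariant of a quasi-split, simply connected, absolutely almost simple
group not of type $E_8$ has trivial kernel.

We also use a simple remark. If $G_0$ is quasi-split and is simply connected or
adjoint, then a maximal torus of a Borel subgroup is quasi-trivial. A
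$G_0$-torsor whose twisted group is quasi-split reduces to this Borel subgroup,
and hence is trivial.

\begin{proposition}\label{quasisplit}
\begin{enumerate}[label=(\alph*)]
\item Suppose $G$ is not of type $E_8$. Let $C$ be a genus one curve over $k$
such that $t_G$ and the quaternion algebra $(-1,-1)$ vanish over $F=k(C)$. Then
$G_F$ is quasi-split.
\item Suppose $G$ is of type $E_8$. There are two quaternion algebras over $k$
such that every field which splits both of them splits $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), we first show that $G$ is quasi-split over each $F_v=k_v(C)$. If $v$
is archimedean, then $F_v$ has no ordering because it splits $(-1,-1)$. So it
has cohomological dimension one, and Steinberg's theorem applies. If $v$ is
finite, then by Kneser's theorem \cite[Theorem~6.5]{PR} the semisimple
anisotropic kernel of $\tilde G$ over $k_v$ is a product of groups
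$R_{k_i/k_v}\SL_1(D_i)$. Each $D_i$ is a Tits algebra of this kernel, and hence
of $G_{k_v}$ \cite[5.5]{T}. That is, up to sign its class is the image of $t_G$
under a character of $Z$ defined over $k_i$. Thus $k_i\otimes_{k_v}F_v$ splits
$D_i$. The anisotropic kernel becomes quasi-split over $F_v$, and so does $G$.

Let $G_0$ be the quasi-split inner form of $\tilde G$. Since $t_G$ vanishes
over $F$, the group $\tilde G_F$ is the twist of $G_0$ by a class
$y\in H^1(F,G_0)$. By the remark above, $y$ is trivial over every $F_v$. By
Kato's theorem its Rost invariant is zero. The field $F$ has no ordering, so it
has cohomological dimension at most $3$. Hence $y$ is trivial.

For (b), let $G_0$ be the split group of type $E_8$ over $\Q$. Eight orthogonal
roots give a homomorphism $\SL_2^8\to G_0$, and the image $T$ of $\SO_2^8$ is a
maximal torus. It is split by $\Q(i)$, and complex conjugation acts by $-1$ on
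its cocharacter lattice $Y$. Since $T(\R)$ is compact, $H^1(\R,T)=Y/2Y$ maps
onto $H^1(\R,G_0)$ \cite[Lemma~10.2]{Ko}. The latter set has three elements.
Lifting the two nontrivial ones to $Y$, we get a homomorphism $\SO_2^2\to T$
over $\Q$ such that $H^1(\R,\SO_2^2)\to H^1(\R,G_0)$ is onto.

By the Hasse principle \cite[Theorem~6.6]{PR}, a class in $H^1(k,G_0)$ is
determined by its images at the real places. For every field $F$, the group
$H^1(F,\SO_2)$ is the subgroup of $\Br(F)$ consisting of the classes $(-1,a)$.
The signs of $a\in k^*$ at the real places can be prescribed. So
$H^1(k,\SO_2^2)\to H^1(k,G_0)$ is onto, and (b) follows.
\end{proof}

\begin{theorem}\label{simple}
Let $G$ be an absolutely almost simple group over a number field $k$, and let
$X$ be a $G$-torsor. There is a genus one curve $C$ over $k$ such that $G$
becomes quasi-split and $X$ becomes trivial over $k(C)$.
\end{theorem}

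\begin{proof}
Let $\mu$ be the kernel of $\tilde G\to G$, and let $x\in H^2(k,\mu)$ be the
obstruction to lifting $X$ to $\tilde G$. Let $G'$ be the twist of $G$ by $X$.
Its Tits class differs from $t_G$ by the image of $\pm x$.

Suppose the type is not $E_8$. Lemma~\ref{center} turns $t_G$ and $x$ into one
Brauer class over an \'etale algebra of degree at most $6$. Theorem~\ref{ten}
gives a curve $C$ such that $t_G$, $x$ and $(-1,-1)$ vanish over $F=k(C)$. By
Proposition~\ref{quasisplit}(a), both $G_F$ and $G'_F$ are quasi-split. In type
$E_8$ we have $x=0$, and we reach the same conclusion by splitting the four
quaternion algebras which Proposition~\ref{quasisplit}(b) attaches to $G$ and
$G'$.

In either case $X_F$ lifts to a torsor under the quasi-split simply connected
group $\tilde G_F$, and the twisted group of this lift is quasi-split. The lift
is therefore trivial, and so is $X_F$.
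\end{proof}

\section{Rational Function Fields}

In this section $k$ is any field of characteristic zero and
$F=k(t_1,\dots,t_r)$. The construction of Section~3 gives an elliptic curve
over a rational function field which, together with its points, depends on ten
parameters. We will see that ten is the maximum, and that there is a similar
bound in every dimension.

Call an extension of $k$ unirational if it is contained in a finitely generated
purely transcendental extension. We use the usual test for this. Let a finite
group $G$ act on a smooth projective complex variety $Y$. An invariant
holomorphic form on $Y$ descends to a holomorphic form on any smooth projective
model of $Y/G$. So if there is a nonzero invariant form of positive degree,
then $\C(Y)^G$ is not unirational.

Cusp forms give holomorphic forms on the fiber powers of the universal abelian
variety (see \cite{Ma}). We need such forms over an arbitrary subvariety of the
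moduli space, with a uniform bound for the power. The standard Hilbert
polynomial argument for effective nonvanishing provides them. Set
\[
e(g)=|\GL_{2g}(\Z/3)|,\qquad s(g)=\bigl(\tfrac12g(g+1)+1\bigr)e(g).
\]

\begin{lemma}\label{forms}
Let $K/k$ be a finitely generated extension, and let $B$ be a nonzero abelian
variety over $K$ of dimension at most $g$. Then $K(B^{s(g)})$ is not
unirational over $k$.
\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed in $K$, and then, by the
Lefschetz principle, that $k=\C$. Choose a polarization of $B$. Let
$K'=K(B[3])$ and $G=\Gal(K'/K)$, so that $|G|\le e(g)$. A basis of $B[3]$ gives
a $G$-equivariant $K'$-point of the fine moduli space of polarized abelian
varieties with level $3$ structure. Let $V^\circ$ be the smooth locus of its
closure, and $\mathcal B\to V^\circ$ the universal family. The group $G$ acts
on both, perhaps not faithfully, and $b=\dim V^\circ$ is at most
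$\frac12g(g+1)$. If $\mathcal B^s$ denotes the fiber power, then
$K(B^s)\supset\C(\mathcal B^s)^G$. It is enough to find, for some
$1\le s\le s(g)$, a nonzero invariant top form on a smooth compactification of
$\mathcal B^s$.

Let $V$ be a smooth projective equivariant compactification of $V^\circ$ with
normal crossings boundary. The local monodromy is unipotent because of the
level structure. Let $\mathcal H$ be the canonical extension to $V$ of the
determinant of the Hodge bundle. It is the pullback of an ample bundle on the
minimal compactification of the moduli space \cite[Chapter~V]{FC}, so it is nef
and big. A section of $\omega_V\otimes\mathcal H^s$ defines a holomorphic top
form on $\mathcal B^s$. The Hodge norm of a local generator of $\mathcal H$
grows at most like a power of a logarithm along the boundary. So this form is
square integrable, and it extends to any smooth compactification.

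Let $\pi:V\to V/G$ be the quotient map. The stabilizers act trivially on the
fibers of $\mathcal H^{|G|}$, so $\mathcal H^{|G|}=\pi^*\mathcal M$ for a line
bundle $\mathcal M$. By Kawamata--Viehweg vanishing, for $j\ge1$ we have
\[
\dim H^0\bigl(V,\omega_V\otimes\mathcal H^{j|G|}\bigr)^G
=\chi\bigl(V/G,(\pi_*\omega_V)^G\otimes\mathcal M^j\bigr).
\]
The sheaf $(\pi_*\omega_V)^G$ has rank one and $\mathcal M$ is nef and big, so
the right side is a nonzero polynomial in $j$ of degree $b$. It does not vanish
at all of $j=1,\dots,b+1$. We take $s=j|G|$ for a $j$ where it does not.
\end{proof}

\begin{lemma}\label{dominate}
Let $B$ be a $K$-simple abelian variety of dimension $h\ge1$, and let
$Z\subset B^m$ be a geometrically irreducible subvariety of dimension at least
$sh$. There is a homomorphism $B^m\to B^s$, given by an integer matrix, under
which $Z$ dominates $B^s$.
\end{lemma}

\begin{proof}
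By induction there is such a homomorphism $\Phi:B^m\to B^{s-1}$ under which $Z$
dominates $B^{s-1}$. Let $T\subset\Lie(B)^m\otimes_KK(Z)$ be the kernel of
$d\Phi$ on the tangent space of $Z$ at its generic point. Then $\dim T\ge h$.
View elements of $\Z^m$ as homomorphisms $B^m\to B$, and choose $\phi\in\Z^m$
for which $V=d\phi(T)$ has the largest possible dimension. If $\dim V=h$, then
$(\Phi,\phi)$ is the required map. So assume $\dim V<h$.

Then $T'=T\cap\ker d\phi$ is nonzero. For every $\psi\in\Z^m$ we have
$d\psi(T')\subset V$, since otherwise $a\phi+\psi$ would have larger rank on
$T$ for all large integers $a$. Thus $T'\subset V^m$.

Let $Z_1\subset B^{s-1}\times B$ be the image of $Z$ under $(\Phi,\phi)$. The
space $V$ is the tangent space of $Z_1$ relative to $B^{s-1}$ at the generic
point, so it is defined over $K(Z_1)$. Let $Y$ be a component of the geometric
generic fiber of $Z\to Z_1$. Its tangent space at its generic point is $T'$. So
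$Y$ has positive dimension, and the invariant one-forms which annihilate $V^m$
vanish on $Y$. Some coordinate projection of $Y$ has positive dimension, and
the differences of its points generate a nonzero abelian subvariety of $B$ over
$\overline{K(Z_1)}$ with Lie algebra in $V$.

The sum of all abelian subvarieties with Lie algebra in $V$ is then nonzero and
proper, and it is defined over $K(Z_1)$. Since $K(Z_1)/K$ is regular, Chow's
theorem shows that it is defined over $K$. This contradicts the simplicity of
$B$.
\end{proof}

\begin{theorem}\label{descent}
For each $g\ge1$ there is an integer $c(g)$, independent of $k$ and $r$, with
the following property. Let $A$ be an abelian variety of dimension $g$ over
$F=k(t_1,\dots,t_r)$, and let $P_1,\dots,P_m\in A(F)$. Then $A$ and all the
$P_i$ are defined over a subfield $F_0\supset k$ of transcendence degree at
most $c(g)$ over $k$. One can take $c(1)=10$.
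\end{theorem}

\begin{proof}
We first descend $A$. Let $F'=F(A[3])$ and $G=\Gal(F'/F)$. A polarization and a
basis of $A[3]$ give an equivariant $F'$-point of a fine moduli space of
dimension $\frac12g(g+1)$. Let $K'\subset F'$ be generated over $k$ by the
coordinates of this point and by the conjugates of a primitive element of
$F'/F$. Then $G$ acts faithfully on $K'$, and by Galois descent $A$ is defined
over $K'^G$. Let $K$ be the algebraic closure of $K'^G$ in $F$. Its
transcendence degree over $k$ is at most $\frac12g(g+1)+e(g)$.

Let $F_0=K(P_1,\dots,P_m)$. We claim that its transcendence degree over $K$ is
less than $g^2s(g)$. Suppose not, and choose a $K$-isogeny from $A$ to a
product of at most $g$ simple factors. For one of these factors $B$, the images
of the $P_i$ give a point of $B^m(F)$ whose locus $Z$ over $K$ has dimension at
least $g\,s(g)$. As $K$ is algebraically closed in $F$, the variety $Z$ is
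geometrically irreducible. Lemma~\ref{dominate} now embeds $K(B^{s(g)})$ in
$F$, contrary to Lemma~\ref{forms}. So we can take
$c(g)=\frac12g(g+1)+e(g)+g^2s(g)$.

Now let $g=1$. Write $A$ as $y^2=x^3+ax+b$, and let $(x_i,y_i)$ be the nonzero
points among the $P_i$. If all $x_iy_i=0$, these points are algebraic over
$k(a,b)$ and we are done. Otherwise we may assume $x_1y_1\ne0$. There is then a
unique scaling $(x,y)\mapsto(u^2x,u^3y)$ after which $x_1=y_1$. Make this
scaling, and set $F_0=k(a,b,x_i,y_i)$.

Let $j$ be the $j$ invariant of $A$. Over $\bar F$, identify $A$ with a
Weierstrass curve $A_0$ defined over $k(j)$, and let $(X_i,Y_i)$ be the images
of the points. By the uniqueness of the scaling, $F_0\subset k(j,X_i,Y_i)$.
Suppose $F_0$ has transcendence degree at least $11$.

If $j$ is transcendental over $k$, then $j$ and some ten of the $X_i$ are
algebraically independent. The curve $A$, its origin and those ten points
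define an embedding $k(M_{1,11})\subset F$. This is impossible, because the
form $\Delta(\tau)\,d\tau\wedge dz_1\wedge\dots\wedge dz_{10}$ shows that
$M_{1,11}$ is not unirational (see \cite{BF}).

Otherwise $j\in k$, and eleven of the $X_i$ are algebraically independent. The
automorphism group of $A_0$ is $\mu_l$ with $l\le6$. The orbit of $l$ of these
points defines an embedding $k(A_0^l/\mu_l)\subset F$. This is also impossible,
because $dz_1\wedge\dots\wedge dz_l$ is invariant under $\mu_l$.
\end{proof}

We return to algebras. Fix a prime $p$ and a nonzero character
$\chi\in H^1(k,\Z/p)$. Let $H\subset\Br(F)$ be generated by the cyclic algebras
$(\chi,t_1),\dots,(\chi,t_r)$. The idea is that $H$ depends on all $r$
variables, while the classes split by a torsor can depend on only boundedly
many. The torsor itself need not descend to a field of small transcendence
degree. We get around this by passing to a henselian field, but only after
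applying Theorem~\ref{descent} over $F$.

\begin{proposition}\label{inertia}
Let $k\subset F_0\subset F$, where $F_0$ has transcendence degree at most $c$
over $k$. Let $A$ be an abelian variety of dimension $g$ over $F_0$, and let
$\xi\in H^1(F,A[n])$. There are fields $\Omega'\supset F$ and
$F_0\subset F_1\subset\Omega'$ such that:
\begin{enumerate}[label=(\alph*)]
\item The restriction of $\xi$ to $\Omega'$ comes from $H^1(F_1,A[n])$.
\item A class of $H$ whose image in $\Br(\Omega')$ comes from $\Br(F_1)$ has
image zero.
\item The image of $H$ in $\Br(\Omega')$ has rank at least $r-c-2g$. If $g=1$
and $k$ has no primitive $p$-th root of one, it has rank at least $r-c-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The field $\Omega=k((t_1))\cdots((t_r))$ is henselian with residue field $k$
and value group $\Gamma=\Z^r$. Its Galois group is $I\rtimes G_k$. Here
$I=\Hom(\Gamma,\hat\Z(1))$ is the inertia group, and $G_k$ is embedded as the
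subgroup fixing a compatible system of roots of the $t_i$. It acts on $I$
through the cyclotomic character, so every closed subgroup of $I$ is normal.

The value group of $F_0$ has rank at most $c$, since elements with independent
values are algebraically independent over $k$. Let $\Gamma_0$ be its saturation
in $\Gamma$, and set $J=\Hom(\Gamma/\Gamma_0,\hat\Z(1))$. This is a direct
summand of $I$ of rank at least $r-c$. The algebraic closure
$\bar F_0\subset\bar\Omega$ is generated by the henselization of $F_0$, which
lies in $\Omega$, together with $\bar k$ and roots of elements of $F_0$. Hence
$J$ acts trivially on $\bar F_0$, and in particular on $A[n]$.

Choose a cocycle representing $\xi$ over $\Omega$. Its restriction to $J$ is a
$G_\Omega$-equivariant homomorphism $J\to A[n]$. Let $J'$ be the kernel. Let
$\Omega'$ be the fixed field of $J'\rtimes G_k$, and set
$F_1=\bar F_0\cap\Omega'$. Since $J'$ acts trivially on $\bar F_0$ and $G_k$
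acts faithfully on $\bar k$, we have
\[
G_{F_1}=G_{\Omega'}/J'=G_k.
\]
The cocycle vanishes on $J'$, so over $\Omega'$ it is inflated from $G_{F_1}$.
This is (a).

The Brauer group of a field of characteristic zero is the second cohomology
group of the roots of unity. So $\Br(k)\to\Br(F_1)$ is an isomorphism. For the
same reason $\Br(k)\to\Br(\Omega'')$ is an isomorphism, where
$\Omega''\supset\Omega'$ is the fixed field of $G_k$. The $t_i$ are $p$-th
powers in $\Omega''$, so $H$ dies there. Thus a class as in (b) agrees over
$\Omega'$ with a class from $\Br(k)$, and this class is zero. This proves (b).

For $\gamma\in\Gamma$, write $t^\gamma$ for the corresponding monomial. Suppose
that $(\chi,t^\gamma)$ is split by $\Omega'$. The field $\Omega'$ is henselian
with residue field $k$, so $\chi$ defines an unramified extension of it of
degree $p$. Being a norm from this extension, $t^\gamma$ has value divisible by
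$p$ in the value group of $\Omega'$. Hence $t^\gamma\in k^*\Omega'^{*p}$, and
$J'$ fixes the $p$-th roots of $t^\gamma$. It follows that the rank in (c) is
at least the dimension of the image of $J'$ in $I/pI$. This dimension is
\[
\dim J/pJ-\dim J/(J'+pJ).
\]
The first term is at least $r-c$. The second is at most $2g$, because $J/J'$
embeds in $A[n]$.

Finally, suppose that $g=1$ and that the second term equals $2$. Then the image
of $J$ contains $A[p]$. So $G_\Omega$ acts on $A[p]$ by scalars, through the
mod $p$ cyclotomic character $\omega$. The Weil pairing gives
$\omega^2=\omega$. Therefore $\omega$ is trivial, and $k$ contains a primitive
$p$-th root of one.
\end{proof}

Recall that a field $F'$ is large if and only if it is existentially closed in
$F'((s))$, and that a field which is henselian for a nontrivial valuation is
large \cite{P}. Here is the second main result.

\begin{theorem}\label{twelve}
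Let $k$ be a field of characteristic zero, $p$ a prime, and
$0\ne\chi\in H^1(k,\Z/p)$. Consider the algebras $(\chi,t_1),\dots,(\chi,t_r)$
over $F=k(t_1,\dots,t_r)$.
\begin{enumerate}[label=(\alph*)]
\item Over every large field $F'\supset F$ they are split by a common genus one
curve. This applies to the henselization of $F$ at any nontrivial valuation.
\item If $r\ge13$, no genus one curve over $F$ splits all of them. If $k$ has
no primitive $p$-th root of one, the same holds for $r\ge12$.
\item If $r>c(g)+2g+g^2$, no torsor under an abelian variety of dimension $g$
over $F$ splits all of them.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), let $E$ be the Tate curve over $F'((s))$ with $q=s^p$. Then
$E[p]=\mu_p\oplus\langle s\rangle$, and the Weil pairing puts the two summands
in duality. Let $\xi$ be the image of $\chi$ under $\Z/p\cong\langle s\rangle$,
and let $C$ be the corresponding torsor. If $P_i$ is the point with parameter
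$t_i$, then $\delta P_i$ is the image of the Kummer class of $t_i$ under
$\mu_p\subset E[p]$. By \eqref{cup}, $\partial P_i$ generates the same subgroup
as $(\chi,t_i)$. So $C$ maps to each of the $r$ Severi--Brauer varieties. The
curve and these maps spread out to a smooth family over a finitely generated
$F'$-subalgebra of $F'((s))$. Since $F'$ is large, this subalgebra has a
homomorphism to $F'$, and we specialize.

For (b), suppose $C$ splits $H$, and let $E$ be its Jacobian. Let $\Lambda$ be
an invariant divisor class on $C$ of least positive degree $n$. There are
integers $m_i$ and points $P_i\in E(F)$ with
\[
(\chi,t_i)=\partial(m_i\Lambda+P_i).
\]
By Theorem~\ref{descent}, $E$ and the $P_i$ are defined over a subfield $F_0$
of transcendence degree at most $10$. Apply Proposition~\ref{inertia} to the
class $\xi$ of $(C,\Lambda)$. By its part (a), over $\Omega'$ the curve $C$ and
all the classes $m_i\Lambda+P_i$ are defined over $F_1$. By its part (b), $H$
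dies in $\Br(\Omega')$. By its part (c), $r\le12$, and $r\le11$ if $k$ has no
primitive $p$-th root of one.

For (c), suppose that a torsor $X$ under $A$ splits $H$. The algebraically
trivial invariant divisor classes on $X$ form the group $A^\vee(F)$. The
N\'eron--Severi group of $X_{\bar F}$ is free of rank at most $g^2$. So if
$H_0=H\cap\partial A^\vee(F)$, then $H/H_0$ has rank at most $g^2$. Choose
finitely many points of $A^\vee(F)$ whose images generate $H_0$. By
Theorem~\ref{descent}, $A^\vee$ and these points, and hence also $A$, are
defined over a subfield $F_0$ of transcendence degree at most $c(g)$. The
torsor $X$ comes from a class $\xi\in H^1(F,A[n])$ for some $n$. Apply
Proposition~\ref{inertia} to $\xi$. As before, $H_0$ dies in $\Br(\Omega')$. So
the image of $H$ has rank at most $g^2$, and $r-c(g)-2g\le g^2$.
\end{proof}

Some bound on $g$ is necessary in (c). By a theorem of Ho and Lieblich
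\cite{HL}, each of the algebras is split by a torsor under an abelian variety,
and the product of these torsors splits them all.

\section{Examples}

We begin with the geometric form of the results over number fields. A
projective homogeneous variety under a quasi-split group has a rational point,
and a rational map from a smooth curve to a projective variety is a morphism.
So Theorems~\ref{ten} and~\ref{simple} give the following.

\begin{corollary}
Let $k$ be a number field.
\begin{enumerate}[label=(\alph*)]
\item Given ten Severi--Brauer varieties over $k$, of any dimensions, there is
a genus one curve over $k$ which maps to all of them.
\item Given an absolutely almost simple $k$-group $G$, there is a genus one
curve over $k$ which maps to every projective homogeneous variety under $G$.
\end{enumerate}
\end{corollary}

Part (b) applies, for example, to the varieties of isotropic ideals of an
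algebra with involution of either kind, and to the flag varieties of the
trialitarian and exceptional groups. One might hope to replace ``absolutely
almost simple'' by ``semisimple'', or ten by any number. The next remark shows
how much that would involve.

\begin{proposition}\label{rank}
If a genus one curve over a number field $k$ splits a subgroup $(\Z/p)^r$ of
$\Br(k)$, then its Jacobian $E$ has rank at least $r-3$ over $k$. Hence if
every finite subgroup of $\Br(k)$ is split by a genus one curve, the ranks of
elliptic curves over $k$ are unbounded.
\end{proposition}

\begin{proof}
The group of invariant divisor classes is an extension of $\Z$ by $E(k)$, and
the torsion of $E(k)$ needs at most two generators. So this group, and every
subgroup of its image under $\partial$, can be generated by
$\operatorname{rank}E(k)+3$ elements. For the last statement, note that
$\Br(k)[p]$ is infinite.
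\end{proof}

For a concrete case of Theorem~\ref{twelve} we go back to the surfaces studied
in \cite{S}. Let $\chi$ be a character of the cyclic cubic field
$\Q(\cos\frac{2\pi}{7})$, and let $X_i$ be the Severi--Brauer surface of
$(\chi,t_i)$ over $F=\Q(t_1,\dots,t_{12})$. Each $X_i$ contains a nine
dimensional family of smooth cubic curves.

\begin{corollary}
No genus one curve over $F$ maps to $X_1\times\dots\times X_{12}$, although
there is such a curve over the henselization of $F$ at every nontrivial
valuation.
\end{corollary}

The phenomenon does not depend on the absence of roots of unity. Take
$k=\C(a)$, $p=2$, and let $\chi$ be the character of $k(\sqrt a)$. Then over
$\C(a,t_1,\dots,t_{13})$ no genus one curve maps to all thirteen of the conics
\[
x^2-ay^2=t_iz^2,\qquad i=1,\dots,13,
\]
even though they all acquire points over the same quadratic extension.

\end{document}
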